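# Polynomial search bounds for rational points on homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cassels proved that a quadric with a rational point has one whose height is polynomial in the coefficients. We prove the same for every homogeneous space of a connected linear algebraic group with connected stabilizers, uniformly over number fields of bounded degree. For an arbitrary action of a linear algebraic group, we show that two points in the same rational orbit are related by a group element of polynomial height. We also show that solvable norm equations have solutions of height polynomial in the discriminant. The starting point is the diameter bound for adelic quotients of Mohammadi, Salehi Golsefidy and Thilmany.

## 1. Introduction

A *search bound* for a class of Diophantine problems bounds the height of the smallest solution, when there is one, in terms of the coefficients [Ma]. The basic example is Cassels' polynomial bound for zeros of quadratic forms [Ca], the quantitative companion of the Hasse–Minkowski theorem.

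The qualitative theory was extended from quadrics to all homogeneous spaces of connected linear groups with connected stabilizers by Kneser, Harder, Chernousov, Sansuc and Borovoi (see [PR, Bo93, Bo96]). We extend Cassels' theorem to the same class.

### Previous results

Polynomial bounds were known for particular families. See [Fu] for a survey of the first two items.

- Quadrics over number fields (Raghavan), affine quadrics (Masser), and quadrics with subvarieties removed [CFH].
- Totally isotropic subspaces (Schlickewei, Vaaler) and zeros of certain hermitian forms (Raghavan, Chan–Fukshansky).
- Equivalence of quadratic forms. After partial results of Dietmann, Li and Margulis [LM] proved Masser's conjecture that even integral equivalence has a polynomial bound in at least three variables.
- Splittings of matrix algebras [IRS].

For norm equations, search bounds are due to Siegel [Si] and Bartels [Ba]. They pass through unit groups and are not polynomial in the discriminant. For general linear groups, equivalence of Galois cocycles is decidable by Sarkisyan's algorithm [Sa] and the Hasse principle, but this gives no polynomial bound.

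To my knowledge, no polynomial bound was known for torsors under arbitrary tori, for torsors under arbitrary semisimple groups, or for arbitrary twisted flag varieties.

### New results

Write Ht for the absolute multiplicative Weil height. Matrices are regarded as points of affine space. Let $k\subset\mathbb C$ be a number field and $X\subset\mathbb P^n_k$ a locally closed subvariety. We say that $(k,X)$ has *complexity at most* $(d,T)$ if:

- $[k:\mathbb Q]\le d$ and $|\operatorname{disc}k|\le T$;
- $X$ is the difference of two closed sets, each defined by forms of degree at most $d$ whose coefficients lie in $k$ and have height at most $T$.

**Theorem 1.** *For all $n,d$ there is $\kappa=\kappa(n,d)$ with the following property. Let $(k,X)$ have complexity at most $(d,T)$, where $T\ge2$. Suppose that $X(\mathbb C)$ is an orbit, with connected stabilizers, of a connected algebraic subgroup of $\mathrm{GL}_{n+1}(\mathbb C)$. If $X(k)\neq\emptyset$, then there is $x\in X(k)$ with*
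$$\operatorname{Ht}(x)\le T^\kappa .$$
*Given any complex form $f$ of degree at most $d$ that does not vanish identically on $X$, one can also require $f(x)\ne0$.*

Neither the height of the group nor that of $f$ enters the bound. The theorem covers all twisted flag varieties embedded by complete linear systems, including those of exceptional groups. It also covers spaces for which the Hasse principle fails.

For the orbit problem, no hypothesis on stabilizers is needed.

**Theorem 2.** *Let $G\subset \mathrm{GL}_n$ be any algebraic group over a number field $k$, acting on a quasi-projective $k$-variety $V\subset\mathbb P^m$. There is $\kappa$ such that, whenever $x,y\in V(k)$ lie in the same $G(k)$-orbit, some $g\in G(k)$ satisfies*
$$gx=y,\qquad \operatorname{Ht}(g)\le \bigl(2\operatorname{Ht}(x)\operatorname{Ht}(y)\bigr)^\kappa .$$

Thus, in fixed dimension and degree, isomorphic rational tensors, forms or algebras always admit an isomorphism whose bit length is linear in that of the input. In particular, these isomorphism problems are in NP.

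**Corollary 3.** *For every $d$ there is $\kappa$ such that the following holds. Let $\ell/k$ be an extension of number fields with $[\ell:\mathbb Q]\le d$. If $a\in k^\times$ is a norm from $\ell$, then $a=N_{\ell/k}(x)$ for some $x\in\ell$ with $\operatorname{Ht}(x)\le(2|\operatorname{disc}\ell|\operatorname{Ht}(a))^\kappa$.*

The analogues for integral points are false, already for binary quadratic equations (Kornhauser; see [Fu]). Our proof does not compute $\kappa$, so it does not improve the explicit exponents known for quadratic forms. Theorem 1 makes no claim about disconnected stabilizers.

### Method

Mohammadi, Salehi Golsefidy and Thilmany [MST] use the uniform spectral gap to show that adelic quotients of simply connected groups have polynomially bounded diameter, up to a term measuring depth in the cusp. We use this to turn a small *adelic* point of a torsor into a small *rational* point (§4). The argument involves a rational point of unknown height, but that height cancels from the estimate.

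Tori have no such spectral gap. For them, Minkowski's theorem bounds the diameter of the idele class group, and we transport this bound through Galois cohomology (§5).

General stabilizers are handled in §6. There we use a fibration due to Borovoi [Bo96] and the Kneser–Harder device of choosing a torus that is anisotropic at one place. We keep track of polynomial bounds with an ultraproduct, as in [Tao].

## 2. The field of numbers of polynomial height

Fix real numbers $T_i\ge2$ for $i\in\mathbb N$, and a nonprincipal ultrafilter on $\mathbb N$. Statements involving $i$ are asserted for almost all $i$ in the sense of the ultrafilter. A sequence $t_i\geq0$ is *moderate* if $t_i\le T_i^C$ for some constant $C$.

Let $F\subset{}^*\mathbb R\subset{}^*\mathbb C$ be the ultrapowers of $\mathbb Q\subset\mathbb R\subset\mathbb C$. Define
$$\bar K=\{(\alpha_i)\in{}^*\mathbb C:\ \alpha_i\text{ is algebraic, of bounded degree and moderate height}\},\qquad K=\bar K\cap F .$$
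The standard height inequalities for sums, products, roots and minimal polynomials show that $K$ is a field and that $\bar K$ is its algebraic closure.

Since $\bar K/K$ is Galois and $\bar K\cap F=K$, the fields $\bar K$ and $F$ are linearly disjoint over $K$. Hence, for a finite extension $K'=K(\theta)$,
$$K'F=K'\otimes_KF\ \text{ is the ultraproduct of the fields }\mathbb Q(\theta_i),\qquad \bar K\cap K'F=K'. \tag{1}$$

**Specialization.** A finite diagram of $K$-varieties has a model over a finitely generated ring $R\subset K$. Representatives of the generators of $R$ define homomorphisms $R\to\mathbb Z[1/\Delta_i]$, where the positive integers $\Delta_i$ are moderate. So a $K$-variety $X$ specializes to $\mathbb Q$-varieties $X_i$. By Łoś's theorem, $X(F)$ and $X({}^*\mathbb R)$ are the ultraproducts of the sets $X_i(\mathbb Q)$ and $X_i(\mathbb R)$.

We may invert any nonzero element of $R$. Therefore a constructible geometric property holds over $K$ if and only if it holds for the specializations. This applies to smoothness, transitivity, connectedness of stabilizers, and being unipotent, semisimple or simply connected. Likewise, the geometric constructions below commute with specialization. The same remarks apply over $K'$.

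We will prove the following statement. Stabilizers always mean geometric stabilizers unless a point is specified.

**Theorem 4.** *Let $K'/K$ be finite. Let $X$ be a homogeneous space of a connected linear $K'$-group, with connected stabilizers. If $X(K'F)\ne\emptyset$, then $X(K')$ is Zariski dense in $X$.*

**Proof of Theorem 1 from Theorem 4.** Suppose that for every $i$ there is a counterexample $(k_i,X_i,f_i,T_i)$ to the statement with $\kappa=i$. Form $K$ using these $T_i$.

By Minkowski's theorem, $k_i=\mathbb Q(\theta_i)$ with $\operatorname{Ht}(\theta_i)$ moderate. Put $K'=K(\theta)$. Discard linearly dependent equations, so that their number is bounded. By (1), the $X_i$ are then the specializations of a $K'$-variety $X$, and $X(K'F)\neq\emptyset$.

Let $G$ be the identity component of the stabilizer of $X$ in $\mathrm{GL}_{n+1}$. Over $\mathbb C$, the group $G_i$ contains the connected group $B_i$ given by the hypothesis. So $G_i$ is transitive on $X_i$.

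Let $H$ be a point stabilizer in $G_i$. We check that $H$ is connected. Every $B_i$-orbit in $G_i/H^\circ$ maps onto $X_i$ and is therefore open. Hence there is only one orbit. Since $B_i\cap H$ is connected, we obtain maps
$$B_i/(B_i\cap H)\longrightarrow G_i/H^\circ\longrightarrow G_i/H .$$
The first is surjective and the composite is bijective. Thus $H=H^\circ$.

Theorem 4 now shows that $X(K')$ is dense in $X$, hence also in $X_{{}^*\mathbb C}$. So some $x\in X(K')$ is not a zero of $f=(f_i)$. It is represented by points $x_i\in X_i(k_i)$ with $f_i(x_i)\neq0$ and $\operatorname{Ht}(x_i)\le T_i^C$. This is a contradiction for $i>C$. ∎

**Proof of Theorem 2 from Theorem 4.** Take counterexamples $(x_i,y_i)$ for $\kappa=i$. Put $T_i=2\operatorname{Ht}(x_i)\operatorname{Ht}(y_i)$ and $K'=Kk$. Then $x,y\in V(K')$, and the $K'$-variety $\{g:gx=y\}$ has a $K'F$-point.

By linear disjointness, the geometric component containing that point is Galois stable, so it is defined over $K'$. It is a torsor under the identity component of the stabilizer of $y$. By Theorem 4 it has a $K'$-point, which gives a contradiction as before. ∎

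**Proof of Corollary 3.** By Minkowski's theorem, $\ell$ has a $k$-basis of height polynomial in $|\operatorname{disc}\ell|$. Also $|\operatorname{disc}k|\le|\operatorname{disc}\ell|$. In this basis, the affine variety $N_{\ell/k}(x)=a$ has coefficients of polynomial height. It is an orbit of the norm-one torus, with trivial stabilizers. Apply Theorem 1. ∎

## 3. Local bounds

A *small set* $S$ is a sequence of finite sets $S_i$ of places of $\mathbb Q$, each containing $\infty$, such that $\prod_{p\in S_i}p$ is moderate. A finite union of small sets is small. We write $\|\cdot\|_v$ for the maximum norm.

**Lemma 5.** *Let $X$ be a smooth geometrically integral $K$-variety. Then $X_i(\mathbb Q_p)\neq\emptyset$ for all $p$ outside a small set. If $X$ is closed in affine space, the points can be chosen with coordinates in $\mathbb Z_p$.*

*Proof.* Choose a smooth model over $R$ with geometrically integral fibres. By the Lang–Weil estimate, there is $p_0$ such that every fibre over a finite field with more than $p_0$ elements has a point. For $p>p_0$ not dividing $\Delta_i$, apply Hensel's lemma. ∎

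A *definable family* is a collection of sets
$$E_{i,v}=\{y\in\mathbb Q_v^r:\ \psi(a_i,y)\text{ holds in }\mathbb Q_v\},$$
where $a\in K^s$ and $\psi$ is a first-order formula in the language of rings. One formula is used at all finite places, and another is allowed at $\infty$.

**Lemma 6.** *Let $S$ be a small set and $E_{i,v}$ a definable family.*

*(a) If $E_{i,v}\ne\emptyset$ for all $v\in S_i$, then there are $y_{i,v}\in E_{i,v}$ with $\prod_{v\in S_i}\max(1,\|y_{i,v}\|_v)$ moderate.*

*(b) If $E_{i,v}$ has nonempty interior for all $v\in S_i$, then there is $y\in K^r$ with $y_i\in E_{i,v}$ for all $v\in S_i$.*

*Proof.* For $p\in S_i$, let $m_{i,p}$ be the least integer $m\ge0$ such that:

- in case (a), $E_{i,p}$ meets $p^{-m}\mathbb Z_p^r$;
- in case (b), $E_{i,p}\supset z_p+p^m\mathbb Z_p^r$ for some $z_p\in p^{-m}\mathbb Z_p^r$.

Define $m_{i,\infty}$ similarly, using a point of $[-2^m,2^m]^r$ in (a), and a cube of side $2^{-m}$ centred at such a point in (b). We claim that
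$$2^{m_{i,\infty}}\prod_{p\in S_i}p^{m_{i,p}}\quad\text{is moderate.} \tag{2}$$

*Large primes.* We use Pas's elimination of field quantifiers [Pa]. It gives a constant $p_0$ and finitely many integer polynomials $g_j$ with the following property. For $p>p_0$, the condition on $m$ is equivalent to a fixed Boolean combination of conditions not involving $m$ and Presburger conditions on $m$ and the $\operatorname{ord}_p g_j(a_i)$. We may omit the $g_j$ with $g_j(a)=0$.

Presburger conditions are Boolean combinations of linear inequalities and congruences. The least solution therefore satisfies
$$m_{i,p}\le C\Bigl(1+\sum_j|\operatorname{ord}_p g_j(a_i)|\Bigr),$$
with $C$ independent of $i$ and $p$. For $b\in\mathbb Q^\times$ we have $\prod_p p^{|\operatorname{ord}_p b|}\le\operatorname{Ht}(b)^2$. So the primes $p>p_0$ contribute a moderate factor to (2).

*The remaining places.* Fix one of the finitely many other places $v$, and suppose $v\in S_i$. Let $K_v$ be the relative algebraic closure of $K$ in the ultrapower ${}^*\mathbb Q_v$. It is real closed or $p$-adically closed. By model completeness, it is an elementary substructure of ${}^*\mathbb Q_v$ (Tarski; [PRo]).

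So the required point, or the centre and radius of the required ball, can be chosen over $K_v$. If $\beta\in K_v^\times$, then $\beta$ and $\beta^{-1}$ are roots of monic polynomials over $K$. Hence $|\beta_i|_v^{\pm1}$ is moderate. This proves (2), and therefore (a).

For (b), suppress $i$ and put
$$q=\prod_{p\in S}p^{m_p},\qquad t=1+2^{m_\infty}q\prod_{p\in S}p .$$
We seek $y=u/(qt)$ with $u\in\mathbb Z^r$. The finite conditions hold if $u\equiv qtz_p\pmod{p^{2m_p}}$ for all $p\in S$. By the Chinese remainder theorem, the resulting $y$ form a translate of $(q/t)\mathbb Z^r$. This translate meets the real cube because $q/t<2^{-m_\infty}$. By (2), a point in the intersection has moderate height. ∎

## 4. Torsors under simply connected groups

Let $\mathbb A$ be the adeles of $\mathbb Q$. For $g\in\mathrm{SL}_N(\mathbb A)$, put
$$\operatorname{Ht}(g)=\prod_v\max(1,\|g_v\|_v),\qquad \operatorname{dep}(g)=\max_{0\ne w\in\mathbb Q^N}\ \prod_v\|g_vw\|_v^{-1}.$$
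The first function extends the height of rational matrices. The second is invariant under right multiplication by $\mathrm{SL}_N(\mathbb Q)$. We have
$$\operatorname{Ht}(gh)\le N\operatorname{Ht}(g)\operatorname{Ht}(h),\qquad \operatorname{Ht}(g^{-1})\le N!\operatorname{Ht}(g)^N,\qquad \operatorname{dep}(g)\le N\operatorname{Ht}(g^{-1}). \tag{3}$$
The last inequality follows from $w=g^{-1}(gw)$ and $\prod_v\|w\|_v\ge1$.

Let $G\subset\mathrm{SL}_N$ be a simply connected semisimple $\mathbb Q$-group. Let $\operatorname{Ht}(G)$ be the height of the Plücker point of its Lie algebra $\mathfrak g$. Fix a small ball $B\subset\mathfrak{sl}_N(\mathbb R)$ about $0$, depending only on $N$, and put $\Omega=\exp(B)\times\prod_p\mathrm{SL}_N(\mathbb Z_p)$. Define
$$\operatorname{vol}(G)=\mu(G(\mathbb A)\cap\Omega)^{-1},$$
where $\mu$ is the Haar measure giving $G(\mathbb A)/G(\mathbb Q)$ mass one.

**Diameter theorem** ([MST, Theorem 1.5], semisimple case). *There is $\kappa_N$ such that, for every such $G$ and every $g\in G(\mathbb A)$, some $\gamma\in G(\mathbb Q)$ satisfies*
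$$\operatorname{Ht}(g\gamma)\le\bigl(2\max\{1,\operatorname{dep}(g),\operatorname{Ht}(G),\operatorname{vol}(G)\}\bigr)^{\kappa_N}.$$

We use two further theorems about such groups.

- The Tamagawa number of $G$ is one ([Kot], together with the next statement).
- A $G$-torsor over $\mathbb Q$ with a real point has a rational point (Kneser–Harder–Chernousov [PR, Chapter 6]).

**Proposition 7.** *Let $G$ be a simply connected semisimple $K$-group and $X$ a left $G$-torsor. If $X({}^*\mathbb R)\ne\emptyset$, then $X(K)\ne\emptyset$.*

*Proof.* Embed $G$ in $\mathrm{SL}_N$ over $K$. Since $\mathrm{SL}_N$-torsors are trivial, $X$ embeds as a closed subvariety of $\mathrm{SL}_N$, with $G$ acting by left multiplication.

*Step 1: $\operatorname{Ht}(G_i)$ and $\operatorname{vol}(G_i)$ are moderate.* The first assertion holds because $\operatorname{Lie}G$ has a $K$-basis.

For the second (compare [EMMV, Appendix B]), let $\mathfrak g_{\mathbb Z}=\operatorname{Lie}G_i\cap M_N(\mathbb Z)$. Let $\omega$ be an invariant top form on $G_i$ taking the value $1$ on a basis of $\mathfrak g_{\mathbb Z}$. Since the Tamagawa number is one, $\mu=\prod_v|\omega|_v$. We bound each local factor of $\mu(G_i(\mathbb A)\cap\Omega)$ from below.

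- At $\infty$, the Euclidean covolume of $\mathfrak g_{\mathbb Z}$ is comparable to $\operatorname{Ht}(G_i)$. The Jacobian of $\exp$ is at least $1/2$ on a ball whose radius depends only on $N$. So the factor is $\gg_N\operatorname{Ht}(G_i)^{-1}$.
- At any prime $p$, the exponential maps $p^2\mathfrak g_{\mathbb Z}\otimes\mathbb Z_p$ injectively into $G_i(\mathbb Q_p)\cap\mathrm{SL}_N(\mathbb Z_p)$, with unit Jacobian. So the factor is at least $p^{-2\dim G}$.
- Spread $G$ out to a closed semisimple subgroup scheme of $\mathrm{SL}_{N,R}$. For $p\nmid\Delta_i$, the factor equals $p^{-\dim G}|G_i(\mathbb F_p)|$. By Steinberg's order formula, this is at least $(1-p^{-2})^N$.

Multiplying gives $\operatorname{vol}(G_i)\ll_N\operatorname{Ht}(G_i)\,\Delta_i^{2\dim G}$.

*Step 2: from an adelic point to a rational point.* Since $X_i(\mathbb R)\ne\emptyset$, there is $x_i\in X_i(\mathbb Q)$. We have no bound on its height. However, $X_i$ has points everywhere locally. So Lemmas 5 and 6(a) give $y_i\in X_i(\mathbb A)$ with $\operatorname{Ht}(y_i)$ moderate.

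Put $g_i=y_ix_i^{-1}\in G_i(\mathbb A)$. Because $x_i\in\mathrm{SL}_N(\mathbb Q)$, we have
$$\operatorname{dep}(g_i)=\operatorname{dep}(y_i),$$
which is moderate by (3). The diameter theorem gives $\gamma_i\in G_i(\mathbb Q)$ with $\operatorname{Ht}(g_i\gamma_i)$ moderate. Now
$$\gamma_i^{-1}x_i=(g_i\gamma_i)^{-1}y_i .$$
The left side lies in $X_i(\mathbb Q)$. The right side has moderate height by (3). This sequence defines a point of $X(K)$. ∎

## 5. Tori

**Proposition 8.** *For every $K$-torus $D$, the map $H^1(K,D)\to H^1(F,D)$ is injective. Equivalently, a $D$-torsor with an $F$-point has a $K$-point.*

*Proof.* Let $L/K$ be a finite Galois extension splitting $D$, with group $\Gamma$. Let $\Lambda$ be the cocharacter lattice of $D$. By (1), $LF$ is an ultraproduct of number fields $L_i$. They are Galois over $\mathbb Q$ with group $\Gamma$. Their discriminants are moderate, because they have generators of moderate height.

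For a $\Gamma$-module $A$, write
$$\mathcal H^r(A)=\hat H^r(\Gamma,\Lambda\otimes A)$$
for Tate cohomology. These functors have long exact sequences and vanish on uniquely divisible modules. They commute with directed unions and with ultraproducts, since the standard complex consists of finite powers of $A$. By Hilbert's Theorem 90, we must show that $\mathcal H^1(L^\times)\to\mathcal H^1((LF)^\times)$ is injective.

Let $J_i$ and $\mathcal C_i$ be the idele group and idele class group of $L_i$. Let $J$ and $\mathcal C$ be their ultraproducts. Using normalized absolute values, define for an idele $x$
$$|x|=\prod_w|x_w|_w,\qquad s(x)=\prod_w\max(|x_w|_w,|x_w|_w^{-1}).$$
Let $J^\flat\subset J$ be the $\Gamma$-submodule on which $s$ is moderate. For $\alpha\in L_i^\times$ we have $s(\alpha)=\operatorname{Ht}(\alpha)^{2|\Gamma|}$. Hence $J^\flat\cap(LF)^\times=L^\times$, and $\mathcal C^\flat=J^\flat/L^\times$ is a submodule of $\mathcal C$.

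*Step 1: $\mathcal H^r(\mathcal C^\flat)\to\mathcal H^r(\mathcal C)$ is an isomorphism.*

We claim that $\mathcal C^\flat$ consists exactly of the classes for which $|x|$ and $|x|^{-1}$ are moderate. One inclusion is clear.

For the other, multiply $x$ by an archimedean element of $J^\flat$ to arrange that $|x_i|=|\operatorname{disc}L_i|^{1/2}$. Minkowski's theorem gives $\alpha_i\in L_i^\times$ with $|\alpha_i|_w\le|x_{i,w}|_w$ for every $w$. Then $s(x_i/\alpha_i)=|x_i|$ is moderate, which proves the claim.

Consequently $\mathcal C/\mathcal C^\flat$ is the quotient of ${}^*\mathbb R_{>0}$ by the subgroup of those $t$ with $t^{\pm1}$ moderate. This quotient is uniquely divisible, and Step 1 follows.

*Step 2: $\mathcal H^r(J^\flat)\to\mathcal H^r(J)$ is injective.*

Let $S$ be a small set containing the ramified primes. Let $J_{i,S}$ be the group of ideles that are units at all places not above $S_i$. Let $J_S$ be the ultraproduct of these groups, and put $J_S^\flat=J_S\cap J^\flat$.

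The quotient $J_S/J_S^\flat$ is torsion-free, because $s(x^m)=s(x)^m$. It is also divisible. Indeed, any $x\in J_{i,S}$ can be written as $y^mz$ in $J_{i,S}$, where $|z_w|_w=1$ at archimedean places and $0\le\operatorname{ord}_wz<m$ at finite places. Then
$$s(z)\le\Bigl(\prod_{p\in S_i}p\Bigr)^{m|\Gamma|},$$
which is moderate. It follows that $\mathcal H^r(J_S^\flat)=\mathcal H^r(J_S)$.

Shapiro's lemma and the cohomological triviality of unramified local units give
$$\mathcal H^r(J_i)=\bigoplus_v\hat H^r(\Gamma_w,\Lambda\otimes L_{i,w}^\times). \tag{4}$$
Here $w$ is a chosen place above $v$, and $\Gamma_w$ is its decomposition group. The group $\mathcal H^r(J_{i,S})$ is the partial sum over $v\in S_i$. So $\mathcal H^r(J_S)$ injects into $\mathcal H^r(J)$.

Finally, $J^\flat$ is the directed union of the $J^\flat_S$, since the product of the primes below the nonunit finite components of $x$ is at most $s(x)$. This proves Step 2. It also shows that the image is $\bigcup_S\mathcal H^r(J_S)$.

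*Step 3: $\mathcal H^0(J^\flat)$ and $\mathcal H^0(J)$ have the same image in $\mathcal H^0(\mathcal C)$.*

The Tate–Nakayama isomorphisms [Ta] identify the map from the $v$-summand of (4) to $\mathcal H^0(\mathcal C_i)$ with the corestriction
$$\hat H^{-2}(\Gamma_w,\Lambda)\to\hat H^{-2}(\Gamma,\Lambda).$$
Its image therefore depends only on the conjugacy class of $\Gamma_w$.

By [LMO], every conjugacy class of $\Gamma$ is the Frobenius class of an unramified prime $p\le2|\operatorname{disc}L_i|^{c}$, with $c$ absolute. These primes, the ramified primes and $\infty$ form a small set $S$. Every decomposition group occurs at some place above $S_i$. So $\mathcal H^0(J_S)$ already has the full image, and Step 3 follows from Step 2.

*Conclusion.* Consider the commutative diagram with exact rows
$$\begin{array}{ccccccc}
\mathcal H^0(J^\flat)&\to&\mathcal H^0(\mathcal C^\flat)&\to&\mathcal H^1(L^\times)&\to&\mathcal H^1(J^\flat)\\
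\downarrow&&\downarrow&&\downarrow&&\downarrow\\
\mathcal H^0(J)&\to&\mathcal H^0(\mathcal C)&\to&\mathcal H^1((LF)^\times)&\to&\mathcal H^1(J).
\end{array}$$
Let $a\in\mathcal H^1(L^\times)$ vanish in the lower row. By Step 2, $a$ comes from some $b\in\mathcal H^0(\mathcal C^\flat)$. The image of $b$ in $\mathcal H^0(\mathcal C)$ comes from $\mathcal H^0(J)$, hence from $\mathcal H^0(J^\flat)$ by Step 3. By Step 1, $b$ itself comes from $\mathcal H^0(J^\flat)$. Thus $a=0$. ∎

**Lemma 9.** *Let $D$ be a $K$-torus and $q:Z\to D$ a smooth morphism of $K$-varieties with $Z({}^*\mathbb R)\neq\emptyset$. Then $q^{-1}(y)$ has a ${}^*\mathbb R$-point for some $y\in D(K)$.*

*Proof.* With $\Gamma$ and $\Lambda$ as above, consider the permutation lattice
$$\bigoplus_{\Gamma'\le\Gamma}\mathbb Z[\Gamma/\Gamma']\otimes\Lambda^{\Gamma'},$$
where $\Gamma$ acts on the first factors. Its natural map to $\Lambda$ is surjective on the invariants of every subgroup of $\Gamma$. It defines a surjection of tori $\pi:P\to D$. The torus $P$ is a product of Weil restrictions of $\mathbb G_m$, so it is open in an affine space.

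A real torus is a product of copies of $\mathbb G_m$, the circle and $\operatorname{Res}_{\mathbb C/\mathbb R}\mathbb G_m$. So $D_i(\mathbb R)$ is generated by its identity component and the points $\lambda(-1)$, for real cocharacters $\lambda$. These cocharacters lift to real cocharacters of $P_i$. Hence $P_i(\mathbb R)\to D_i(\mathbb R)$ is onto.

The sets $\{u\in P_i(\mathbb R):\pi_i(u)\in q_i(Z_i(\mathbb R))\}$ are therefore nonempty. They form a definable family, and they are open because $q$ is smooth. Lemma 6(b), with $S=\{\infty\}$, gives $u\in P(K)$ lying in them. Take $y=\pi(u)$. ∎

## 6. Homogeneous spaces

If $X$ is a homogeneous space of $G$ and $G'\subset G$ is a normal $K$-subgroup, then the quotient $G'\backslash X$ exists by Galois descent [Bo96, §3]. It is a homogeneous space of $G/G'$. The quotient map is smooth, and its geometric fibres are the $G'$-orbits.

### Unipotent stabilizers

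Part (a) of the next lemma is classical (Springer, Douai; see [Bo93]).

**Lemma 10.** *Let $X$ be a homogeneous space of a linear $K$-group $G$, with unipotent stabilizers.*

*(a) There are a $G$-torsor $\tilde X$ and an equivariant $K$-morphism $\tilde X\to X$.*

*(b) If $G$ is simply connected semisimple and $X({}^*\mathbb R)\ne\emptyset$, then $X(K)\neq\emptyset$.*

*Proof.* (a) Let $x\in X(\bar K)$ have stabilizer $U$. Choose a locally constant map $\sigma\mapsto g_\sigma\in G(\bar K)$ on $\operatorname{Gal}(\bar K/K)$, with $g_1=1$ and $g_\sigma\sigma(x)=x$. Then
$$u_{\sigma,\tau}=g_\sigma\,\sigma(g_\tau)\,g_{\sigma\tau}^{-1}\in U .$$
The maps $u\mapsto g_\sigma\sigma(u)g_\sigma^{-1}$ preserve $U$ and its derived series $U^{(j)}$.

Suppose that all $u_{\sigma,\tau}$ lie in $U^{(j)}$. Then these maps make $U^{(j)}/U^{(j+1)}$ a discrete Galois module, and $u_{\sigma,\tau}$ defines a 2-cocycle in it. The module is a $\mathbb Q$-vector space, so the cocycle is a coboundary. After multiplying the $g_\sigma$ by elements of $U^{(j)}$, we may assume that all $u_{\sigma,\tau}$ lie in $U^{(j+1)}$.

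After finitely many steps, $g_\sigma$ is a 1-cocycle. The twisted Galois action $g\mapsto\sigma(g)g_\sigma^{-1}$ defines a left torsor $\tilde X$. The map $g\mapsto gx$ descends to $\tilde X\to X$.

(b) The fibre of $\tilde X\to X$ over a ${}^*\mathbb R$-point is a torsor under a unipotent group, so it has a ${}^*\mathbb R$-point. Apply Proposition 7 to $\tilde X$. ∎

### Removing the characters of the stabilizer

For a linear $\bar K$-group $H$, let $H_1$ be the intersection of the kernels of its characters. If $H$ is connected, then $H_1=R_u(H)[H,H]$. This group is connected and has no nontrivial characters. If $H$ is also solvable, then $H_1$ is unipotent.

**Lemma 11.** *Let $G$ be a connected reductive $K$-group whose derived group $G'$ is simply connected. Let $X$ be a homogeneous space of $G$ with stabilizer $H$, and suppose $X(F)\ne\emptyset$. Then there is a $K$-morphism $X'\to X$, where $X'$ is a homogeneous space of $G'$ with stabilizers isomorphic to $H_1$ and $X'({}^*\mathbb R)\neq\emptyset$.*

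*Proof.* Choose a finite extension $L/K$, a point $x\in X(L)$ with stabilizer $H$, and $L$-characters $\chi_1,\dots,\chi_r$ of $H$ whose common kernel is $H_1$. They define a $G_L$-equivariant $\mathbb G_m^r$-torsor
$$Q=G_L\times^H\mathbb G_m^r\longrightarrow X_L .$$
Pull back $\operatorname{Res}_{L/K}Q$ along the diagonal $X\to\operatorname{Res}_{L/K}X_L$. We obtain a $G$-equivariant torsor $Z\to X$ under $P=\operatorname{Res}_{L/K}\mathbb G_m^r$. Thus $Z$ is homogeneous under $G\times P$. By Hilbert's Theorem 90, $Z(F)\ne\emptyset$.

The group $H$ acts on the geometric fibre above $x$ through a homomorphism to the torus $P_{\bar K}$. Its components include the $\chi_j$, so its kernel is $H_1$. Moreover $H_1\subset G'$, since $G/G'$ is a torus. Hence the stabilizers of $G'$ on $Z$ are conjugates of $H_1$.

Let $q:Z\to Y=G'\backslash Z$ be the quotient map. The variety $Y$ is homogeneous under the torus $(G/G')\times P$. It is therefore a torsor under a quotient torus $D$. It has an $F$-point, so $Y\simeq D$ by Proposition 8. Take $X'=q^{-1}(y)$, with $y$ given by Lemma 9. ∎

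### Stabilizers without characters

We use two results of Borovoi [Bo93, §7]. In both, $V$ is a homogeneous space of a simply connected semisimple group, with connected geometric stabilizer $H$.

**(B1)** Over $\mathbb Q_p$: if $H$ has no nontrivial characters, then $V(\mathbb Q_p)\ne\emptyset$.

**(B2)** Over $\mathbb Q$: if $V$ has points over all completions, and $H^{\rm tor}$ is anisotropic over some $\mathbb Q_p$, then $V(\mathbb Q)\neq\emptyset$.

Here $H^{\rm tor}$ is the canonical form, over the base field, of the largest torus quotient of $H$. Over any extension where $V$ has a point, it is the largest torus quotient of the stabilizer of that point.

**Lemma 12.** *Let $X$ be a homogeneous space of a simply connected semisimple $K$-group $G$. Suppose its stabilizer $H$ is connected and has no nontrivial characters. If $X({}^*\mathbb R)\ne\emptyset$, then $X(K)\ne\emptyset$.*

*Proof.* We will construct a homogeneous space $X^c\to X$ over $K$ that has connected solvable stabilizers and an $F$-point.

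For a point $x$ of $X$, let $G_x$ be its stabilizer. The group $M_x=G_x/R_u(G_x)$ is semisimple. By Lemma 10 we may assume it is nontrivial. Its Lie algebra $\mathfrak m_x$ is the fibre of a $G$-equivariant vector bundle $W\to X$ defined over $K$.

Over $\bar K$, write $H=U\rtimes M$ with $U=R_u(H)$. Then $W_{\bar K}=G_{\bar K}\times^H\mathfrak m$, and
$$K[W]^G\otimes_K\bar K=\bar K[\mathfrak m]^M .$$
By Chevalley's theorem, this is a graded polynomial ring. Hence so is $K[W]^G$: lift a homogeneous basis of $I/I^2$, where $I$ is the ideal of elements of positive degree. We obtain a $G$-invariant $K$-morphism
$$\chi:W\to\mathbf A^r$$
to affine space, which restricts to the adjoint quotient on each $\mathfrak m_x$.

We use the following standard facts [Kos]. The regular semisimple locus $W^{\rm rs}$ is the preimage of a dense open subset of $\mathbf A^r$, and $\chi$ is smooth on it. The regular nilpotent elements of $\mathfrak m$ form one $M$-orbit. If $\mathfrak m_x$ contains a regular nilpotent element over some field, then the Kostant slice through that element is a section of $\chi|_{\mathfrak m_x}$ over the same field.

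*Step 1: choosing $c$.* The regular nilpotent locus in $W$ is a single geometric $G$-orbit, so it is smooth and geometrically integral. By Lemma 5, its specializations have $\mathbb Q_p$-points outside a small set $S$. We may assume $2\in S_i$. The Kostant slice gives
$$\chi_i(W_i(\mathbb Q_p))=\mathbb Q_p^r\qquad(p\notin S_i). \tag{5}$$

Put $E_{i,\infty}=\chi_i(W_i^{\rm rs}(\mathbb R))$. For a prime $p$, let $E_{i,p}$ be the image under $\chi_i$ of the set of $(x,\xi)\in W_i^{\rm rs}(\mathbb Q_p)$ for which the torus $Z_{M_x}(\xi)$ is anisotropic.

Anisotropy means that $\xi$ lies in no proper parabolic $\mathbb Q_p$-subalgebra of $\mathfrak m_x$. The triples $(x,\xi,\mathfrak p)$, with $\mathfrak p\subset\mathfrak m_x$ a proper parabolic subalgebra containing $\xi$, form a $K$-variety that is proper over $W$. So the anisotropy condition is definable and open. Since $\chi$ is smooth on $W^{\rm rs}$, the $E_{i,v}$ form a definable family of open sets.

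These sets are nonempty. At $\infty$ this follows from the hypothesis. At $p$, (B1) gives $x\in X_i(\mathbb Q_p)$. The semisimple $p$-adic group $M_x$ has an anisotropic maximal torus [PR, Theorem 6.21]. Take a regular element $\xi$ of its Lie algebra.

Lemma 6(b) now gives $c\in K^r$ with $c_i\in E_{i,v}$ for all $v\in S_i$. In particular, $\chi^{-1}(c)\subset W^{\rm rs}$.

*Step 2: the space $X^c$.* For $\eta\in\operatorname{Lie}G_x$, write $\bar\eta$ for its image in $\mathfrak m_x$. Put
$$X^c=\{(x,\eta)\in X\times\operatorname{Lie}G:\ \eta\in\operatorname{Lie}G_x\text{ is semisimple and }\chi(x,\bar\eta)=c\}.$$
Every semisimple element of $\operatorname{Lie}H$ is $H$-conjugate into $\mathfrak m$. The elements of $\mathfrak m$ with invariant $c$ form one $M$-orbit. So $X^c$ is a single geometric $G$-orbit. It is Galois stable, hence a homogeneous space of $G$ over $K$.

For $\eta\in\mathfrak m$, the stabilizer is $Z_U(\eta)\rtimes Z_M(\eta)$. The first factor is unipotent and the second is a maximal torus of $M$. So the stabilizer is connected and solvable.

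*Step 3: points on $X^c$.* By (5) and the choice of $c$, for every place $v$ there is $(x,\xi)\in W_i(\mathbb Q_v)$ with $\chi_i(x,\xi)=c_i$. Lift $\xi$ to $\operatorname{Lie}G_x$ over $\mathbb Q_v$, and let $\eta$ be the semisimple part of the lift. Then $\bar\eta=\xi$, so $(x,\eta)\in X_i^c(\mathbb Q_v)$.

The largest torus quotient of the stabilizer of $(x,\eta)$ is $Z_{M_x}(\xi)$. At $v=2$ we can choose this torus anisotropic. By (B2), $X_i^c(\mathbb Q)\ne\emptyset$. Thus $X^c(F)\ne\emptyset$.

Apply Lemma 11 to $X^c$. It gives $X'\to X^c$, where $X'$ is homogeneous under $G$, has unipotent stabilizers, and has a ${}^*\mathbb R$-point. By Lemma 10(b), $X'(K)\ne\emptyset$. Projecting to $X$ finishes the proof. ∎

### Proof of Theorem 4

The rational points of a connected linear group in characteristic zero are Zariski dense. It therefore suffices to find one $K'$-point of $X$. By (1) and Weil restriction, we may assume $K'=K$. Let $G$ be the group acting on $X$.

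The quotient $R_u(G)\backslash X$ is homogeneous under $G/R_u(G)$. It has connected stabilizers and an $F$-point. The fibre over any of its $K$-points is homogeneous under $R_u(G)$. That fibre has a $K$-point by Lemma 10(a), since torsors under unipotent groups are trivial. So we may assume that $G$ is reductive.

There is a surjection $\tilde G\to G$ of connected reductive $K$-groups whose kernel is a central torus and for which the derived group of $\tilde G$ is simply connected (a $z$-extension [MS, Proposition 3.1]). The stabilizers in $\tilde G$ are still connected. Replace $G$ by $\tilde G$.

Lemma 11 now gives a $K$-morphism $X'\to X$ with $X'({}^*\mathbb R)\ne\emptyset$. The variety $X'$ is homogeneous under a simply connected semisimple group. Its stabilizers are connected and have no nontrivial characters. By Lemma 12, $X'(K)\ne\emptyset$. Hence $X(K)\neq\emptyset$. ∎

This completes the proofs of Theorems 1 and 2 and of Corollary 3.
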